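\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage[utf8]{inputenc}

\newcommand\R{\mathbb{R}}
\newcommand\Sph{\mathbb{S}}
\newcommand\calC{\mathcal{C}}
\newcommand\Cot{\mathrm{Cot}}
\newcommand\diam{\mathop{\mathrm{diam}}}
\newcommand\avg{\mathop{\mathrm{avg}}\nolimits}
\newcommand\id{\mathrm{id}}
\newcommand\SO{\mathrm{SO}}
\newcommand\eps{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}
\begin{center}
{\LARGE Quasisymmetric uniformization of three-manifolds\\[1mm] with bounded total Cotton curvature\\[5mm]}
{Claude. Autonomous unpublished manuscript}\\[5mm]
\begin{minipage}[c]{0.8\textwidth}
We characterize, with uniform bounds, the Ahlfors regular Riemannian three-manifolds with Cotton tensor bounded in $L^1$ that are quasisymmetric to $\Sph^3$ or $\R^3$. The criterion is a linear simple connectivity of shells. Linear local contractibility, which is the criterion for surfaces, suffices when the $L^1$ norm is small, and the dilatation is then controlled linearly by this norm. A conformally flat variant of Whitehead's construction shows that it does not suffice when the norm is only bounded.
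\end{minipage}
\end{center}

\section{Introduction}

The uniformization theorem of Bonk and Kleiner \cite{BK} states that an Ahlfors $2$-regular metric two-sphere is quasisymmetric to the round sphere if and only if it is linearly locally contractible. The result is quantitative, and therefore has content for smooth metrics too: the distortion is bounded in terms of volume growth and topology alone.

In dimension three the corresponding statement is false, by examples of Semmes \cite{Se}, and one would like to know which additional information restores it. A basic difference from surfaces is that isothermal coordinates need not exist. The obstruction is the Cotton tensor, whose only conformally invariant Lebesgue norm is the $L^1$ norm. We determine what a bound on this norm implies for the uniformization problem.

Throughout, $(M,g)$ is a smooth, complete, connected Riemannian three-manifold without boundary. Its Schouten tensor is $P=\mathrm{Ric}-\frac14\mathrm{Scal}\,g$, its Cotton tensor is $\Cot_{ijk}=\nabla_kP_{ij}-\nabla_jP_{ik}$, and
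\[
\calC(U):=\int_U|\Cot|_g\,dv_g
\]
is the total Cotton curvature of $U\subset M$. The \emph{model} of $M$ is $\Sph^3$ if $M$ is compact, and $\R^3$ otherwise. For $0\le s<r$ we write $S(x,s,r):=B(x,r)\setminus B(x,s)$, with $B(x,0)=\emptyset$. Given $A\ge1$, we consider the following conditions, required for all $x\in M$.
\begin{itemize}
\item[(A)] $A^{-1}r^3\le\mathrm{vol}\,B(x,r)\le Ar^3$ for $r\le\diam M$.
\item[(C)] $B(x,r)$ is contractible in $B(x,Ar)$ for $r\le\diam M/A$.
\item[(S)] For all $0\le s<r$, any two points of $S(x,s,r)$ can be joined, and any loop in $S(x,s,r)$ can be contracted, within $S(x,s/A,Ar)$.
\end{itemize}
An embedding $F$ is $K$-quasiconformal if $F\in W^{1,3}_{\rm loc}$ and $\|dF\|^3\le K|\det dF|$ almost everywhere. Given a homeomorphism $\eta$ of $[0,\infty)$, it is $\eta$-quasisymmetric if $d(x,y)\le t\,d(x,z)$ implies $d(Fx,Fy)\le\eta(t)\,d(Fx,Fz)$.

\begin{theorem}\label{thbounded}
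For all $A$ and $E$ there is $\eta$ such that every $M$ which satisfies {\rm(A)}, {\rm(S)} and $\calC(M)\le E$ is the image of its model under an $\eta$-quasisymmetric homeomorphism. Conversely, every $\eta$-quasisymmetric image of $\Sph^3$ or $\R^3$ satisfies {\rm(S)}, with a constant depending only on $\eta$.
\end{theorem}

\begin{theorem}\label{thsmall}
For every $A$ there are $\eps>0$ and $\eta$ with the following property. If $M$ is simply connected and satisfies {\rm(A)}, {\rm(C)} and $\calC(M)\le\eps$, then there is an $\eta$-quasisymmetric homeomorphism from its model onto $M$ which is $K$-quasiconformal, with
\begin{equation}\label{linear}
K\le1+c\,\calC(M)
\end{equation}
for an absolute constant $c$.
\end{theorem}

\begin{theorem}\label{thexample}
There are $A$, $E$ and a sequence of metrics on $\Sph^3$ which satisfy {\rm(A)}, {\rm(C)} and $\calC\le E$, and are not uniformly quasisymmetric to the round sphere. There is also a noncompact manifold which satisfies {\rm(A)} and {\rm(C)}, is conformally flat outside a compact set, and is not homeomorphic to $\R^3$.
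\end{theorem}

No bound on the Ricci or scalar curvature is assumed. The quantities $\eps$ and $\eta$ are obtained by compactness and are not explicit. Theorem \ref{thbounded} uses the Poincar\'e conjecture, whereas Theorem \ref{thsmall} does not.

For compact $M$ with $\calC(M)=0$, the estimate \eqref{linear} is Kuiper's theorem \cite{Ku}. Conformal curvature tensors of rough metrics were studied by Liimatainen and Salo \cite{LS}, and a Huber-type theorem in dimension four was proved by Laurain and Martino \cite{LM}. Topological conclusions from the smallness of the full curvature tensor in $L^{n/2}$, which is not a conformally invariant assumption, can be found in \cite{CHL}. We know of no earlier parametrization theorem based on the $L^1$ norm of the Cotton tensor. Self-similar metrics on Whitehead-type towers go back to Semmes \cite{Se}, see also \cite{PV}. The new point in Theorem \ref{thexample} is that the tower can be made conformally flat.

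The analytic difficulty is that Calder\'on--Zygmund theory fails in $L^1$. Up to quadratic terms, however, the Cotton tensor is the row-wise curl of $P$. The endpoint estimate of Bourgain and Brezis \cite{BB}, in the form given for incompatible matrix fields by Conti and Garroni \cite{CG}, then shows that $P$ is close to a Hessian in $L^{3/2}$, and a conformal change removes the Hessian. Uhlenbeck's gauge and the bounded primitives of \cite{BB} turn this into an estimate for charts. The passage to global statements follows the blow-up and energy induction schemes of Anderson and Cheeger \cite{An,AC}.

\section{Proof of the results}

We write $B_r$ for the Euclidean ball centered at the origin, $B:=B_1$, and $c$ for a positive constant that may change from line to line. Up to Lemma \ref{leminterp} all constants are absolute. We use four known facts.
\begin{itemize}
\item[(F1)] There is a linear operator $T$ on forms of positive degree on $B$ with $\alpha=dT\alpha+Td\alpha$. It is bounded from $L^p$ to $W^{1,p}$ for $1<p<\infty$, and preserves smoothness on $\overline B$ \cite{CM}.
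\item[(F2)] For every one-form $\alpha\in W^{1,3}(B)$ there is a one-form $y$ with $dy=d\alpha$ and $\|y\|_{L^\infty}+\|Dy\|_{L^3}\le c\|\alpha\|_{W^{1,3}}$. This is \cite[Theorem 5]{BB}, applied to an extension of $\alpha$.
\item[(F3)] Every smooth one-form on $\overline B$ can be written as $\alpha=du+Y$ with $\|Y\|_{L^{3/2}}\le c\|d\alpha\|_{L^1}$. See \cite[Lemma 2.1 and the proof of Theorem 1.1]{CG} for the cube. The estimate is invariant under bi-Lipschitz changes of variables.
\item[(F4)] An $\SO(3)$ connection on $B$ whose curvature $\Omega$ is small in $L^{3/2}$ has a gauge in which $\|\omega\|_{L^3}\le c\|\Omega\|_{L^{3/2}}$. If the connection is smooth on $\overline B$, the gauge transformation is in $W^{2,2}(B)$ \cite[Theorems 1.3 and 2.1]{Uh}.
\end{itemize}

\begin{lemma}\label{lembb}
Let $\varphi\in C^\infty(\overline B)$ with $\|D\varphi\|_{L^3}$ sufficiently small, and let $\theta$ be a smooth one-form on $\overline B$ with $\|e^{-\varphi}d\theta\|_{L^3}\le\kappa$, where $\kappa>0$. Then there is $f\in C^\infty(\overline B)$ such that $y:=e^{-\varphi}(\theta-df)$ satisfies
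\[
\|y\|_{L^\infty}+\|Dy\|_{L^3}\le c\kappa .
\]
\end{lemma}

\begin{proof}
Set $d_\varphi:=e^{-\varphi}de^{\varphi}=d+d\varphi\wedge{}$. Let $\xi\in L^3$ be a two-form with $d_\varphi\xi=0$. Then $d\xi=-d\varphi\wedge\xi$, and the embedding $W^{1,3/2}\subset L^3$ gives $\|Td\xi\|_{L^3}\le c\|D\varphi\|_{L^3}\|\xi\|_{L^3}$. By (F2), applied to $T\xi$, there is $y_0$ with $dy_0=\xi-Td\xi$ and $\|y_0\|_{L^\infty}+\|Dy_0\|_{L^3}\le c\|\xi\|_{L^3}$. The remainder
\[
\xi-d_\varphi y_0=Td\xi-d\varphi\wedge y_0
\]
is again $d_\varphi$-closed, and its $L^3$ norm is at most $\frac12\|\xi\|_{L^3}$. We start from $\xi=e^{-\varphi}d\theta$, iterate and sum. This gives $y$ with the required bound and $d(\theta-e^\varphi y)=0$, so that $\theta-e^\varphi y=df$.

Finally we dilate $f$ slightly and mollify it. Under this operation $\theta$ converges in $C^1$, $e^\varphi y$ converges in $W^{1,3}$, and the bound on $\|y\|_{L^\infty}$ is preserved up to $o(1)$ because $\varphi$ is uniformly continuous.
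\end{proof}

Let $\gamma=e^{2\varphi}\hat\gamma$, with $\det\hat\gamma=1$, be a metric on an open set $V\subset\R^3$, and let $\Gamma_\gamma$ denote its Christoffel symbols. Using Euclidean norms of the components, we set
\[
N(\gamma;V):=\|\hat\gamma-I\|_{L^\infty(V)}+\|\Gamma_\gamma\|_{L^3(V)}+\|P_\gamma\|_{L^{3/2}(V)} .
\]
This quantity is invariant under similarities and under multiplication of $\gamma$ by a constant. If it is small, then $|\Gamma_\gamma|$ is comparable to $|D\varphi|+|D\hat\gamma|$, and $\calC(V)$ is comparable to $\|\Cot\|_{L^1(V)}$. A metric is \emph{$\delta$-flat} on $V$ if it is conformal to some $\gamma$ with $N(\gamma;V)\le\delta$. We recall that
\begin{equation}\label{conf}
P_{e^{2\sigma}\gamma}=P_\gamma-\nabla_\gamma^2\sigma+d\sigma\otimes d\sigma-\tfrac12|d\sigma|_\gamma^2\,\gamma .
\end{equation}

\begin{lemma}\label{lemimprove}
There are $\eps_0,c_0>0$ with the following property. Let $\gamma$ be smooth on $\overline B$ with $N(\gamma;B)\le N\le\eps_0$, and let $\delta>0$ satisfy $\delta\ge c_0\,\calC(B)$. Then there is a smooth embedding $\psi:\overline B\to\overline B$ such that $|\psi-\id|\le cN$ and $\psi^*\gamma$ is $\delta$-flat on $B$.
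\end{lemma}

\begin{proof}
We may assume $N>\delta$, so that $\kappa:=\calC(B)+N^2\le(c_0^{-1}+\eps_0)N$. We construct $\psi$ with $|\psi-\id|\le cN$, and a metric $\gamma'$ conformal to $\gamma$, such that
\begin{equation}\label{onestep}
N(\psi^*\gamma';B)\le c\kappa .
\end{equation}
For $c_0$ large and $\eps_0$ small the right-hand side is at most $N/2$. Since $\calC(B)$ does not increase under pull-back by $\psi$, finitely many repetitions prove the lemma.

First we choose the conformal factor. The one-forms $P_i:=P_{ij}dx^j$ satisfy $|dP_i|\le c(|\Cot|+|\Gamma||P|)$, hence $\|dP_i\|_{L^1}\le c\kappa$. Write $P_i=du_i+Y_i$ as in (F3) and set $b_i:=TP_i$. Then
\[
\|P_i-db_i\|_{L^{3/2}}=\|Y_i-dTY_i\|_{L^{3/2}}\le c\kappa .
\]
As $P$ is symmetric, $b:=b_idx^i$ satisfies $\|db\|_{L^{3/2}}\le c\kappa$. Therefore $\sigma:=Tb$ satisfies $\|b-d\sigma\|_{W^{1,3/2}}\le c\kappa$, and
\[
\|P-D^2\sigma\|_{L^{3/2}}\le c\kappa .
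\]
We subtract an affine function from $\sigma$ so that $D\sigma$ and $\varphi':=\varphi+\sigma$ have average zero. Then $\|D\sigma\|_{L^3}\le cN$. By \eqref{conf}, the metric $\gamma':=e^{2\sigma}\gamma$ obeys
\begin{equation}\label{smallP}
\|\Gamma_{\gamma'}\|_{L^3}\le cN,\qquad\|P_{\gamma'}\|_{L^{3/2}}\le c\kappa .
\end{equation}

Next we choose a frame. In dimension three $P$ determines the full curvature tensor. By (F4) there is an oriented orthonormal coframe $\theta=e^{\varphi'}\Theta\,dx$ of $\gamma'$ whose connection form satisfies $\|\omega\|_{L^3}\le c\kappa$. We may take it smooth, by approximating the gauge transformation in $C^0\cap W^{1,3}$. We have $\Theta^T\Theta=\hat\gamma$ and $|D\Theta|\le c(|\omega|+|\Gamma_{\gamma'}|)$, so $\|D\Theta\|_{L^3}\le cN$. After a constant rotation of $\theta$, the inequalities of Poincar\'e and Trudinger give
\[
\|\Theta-I\|_{L^{12}}+\|e^{\varphi'}-1\|_{L^{12}}\le cN .
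\]

Finally we integrate the frame. Since $d\theta=-\omega\wedge\theta$, Lemma \ref{lembb} yields a smooth map $f:\overline B\to\R^3$ with
\[
Df=e^{\varphi'}(\Theta-y),\qquad\|y\|_{L^\infty}+\|Dy\|_{L^3}\le c\kappa .
\]
In particular $f$ has positive Jacobian and bounded dilatation, and $\|Df-I\|_{L^6}\le cN$. After adding a constant we have $|f-\id|\le c_1N$. By degree theory each point of $\overline B_\lambda$, $\lambda:=1-2c_1N$, has exactly one preimage, and we set $\psi(x):=f^{-1}(\lambda x)$. In the coordinates $f$ the inverse matrix of $\gamma'$ is
\[
G=(\Theta-y)\hat\gamma^{-1}(\Theta-y)^T .
\]
Since $\Theta\hat\gamma^{-1}\Theta^T=I$, we get $\|G-I\|_{L^\infty}+\|DG\|_{L^3}\le c\kappa$. The $L^3$ norm of a gradient and the $L^{3/2}$ norm of a covariant two-tensor change by a bounded factor under a map of bounded dilatation. Together with \eqref{smallP} this proves \eqref{onestep}.
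\end{proof}

In what follows, the terms of a sequence of maps or metrics on an open set need only be defined on each compact subset for large $k$. We say that a sequence of metrics $g_k$ \emph{flattens} on $V$ if it is $o(1)$-flat on every $V'\Subset V$.

This property is local. Indeed, suppose that $N(e^{2\varphi_k^a}\hat g_k;V_a)\to0$ on finitely many balls $V_a$. After subtracting constants, $\varphi^a_k\to0$ in $W^{1,3}(V_a)$. Let $\zeta_a$ be a partition of unity and $\varphi_k:=\sum\zeta_a\varphi_k^a$. By \eqref{conf}, in $P_{e^{2\varphi_k}\hat g_k}-\sum\zeta_aP_{e^{2\varphi^a_k}\hat g_k}$ the terms $P_{\hat g_k}$ and the second derivatives of $\varphi_k^a$ cancel. The remaining terms tend to zero in $L^{3/2}$.

The property is also invariant under a M\"obius map $m$. If $e^w$ is the conformal factor of $m^{-1}$, one replaces $\gamma_k$ by $m^*(e^{2w}\gamma_k)$. Since $e^{2w}I$ is flat, this produces only errors of order $|\Gamma_{\gamma_k}|+|\hat\gamma_k-I|$. Hence flattening makes sense on any conformally flat manifold.

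The transition maps between $\delta$-flat charts need not be close to M\"obius maps in $C^1$, so they cannot be cut off directly. The next lemma deals with this.

\begin{lemma}\label{leminterp}
Let $\tau_k:V\to\R^3$ be smooth embeddings converging locally uniformly to the identity, such that both $g_k$ and $\tau_k^*g_k$ flatten on $V$. Let $O\Subset V$ be open, and let $Z_1,Z_2$ be disjoint relatively closed subsets of $V$. Then for large $k$ there are smooth embeddings $\hat\tau_k:O\to V$ converging uniformly to the identity, equal to $\tau_k$ on $Z_1\cap O$ and to $\id$ on $Z_2\cap O$, such that $\hat\tau_k^*g_k$ flattens on $O$.
\end{lemma}

\begin{proof}
On compact sets the dilatation of $\tau_k$ tends to $1$ uniformly. We first show that
\begin{equation}\label{bk}
\beta_k:=|D^2\tau_k|/|D\tau_k|\to0\quad\text{in }L^3_{\rm loc}(V).
\end{equation}
Fix a ball $B'\Subset V$. On a slightly larger ball we have $\tau_k^*\gamma_k'=e^{2\sigma_k}\gamma_k$, where $N(\gamma_k)$ and $N(\gamma'_k)$ tend to zero. The transformation rule
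\begin{equation}\label{christoffel}
\Gamma_{\tau^*\gamma'}=(D\tau)^{-1}\big[D^2\tau+(\Gamma_{\gamma'}\circ\tau)(D\tau,D\tau)\big]
\end{equation}
reduces \eqref{bk} to $\|D\sigma_k\|_{L^3(B')}\to0$. By \eqref{conf}, $|D^2\sigma_k|\le c|D\sigma_k|^2+h_k$ with $h_k\to0$ in $L^{3/2}(B')$. The Sobolev inequality then gives, uniformly over balls $B''\subset B'$,
\begin{equation}\label{riccati}
\|D\sigma_k\|_{L^3(B'')}\le c_2\|D\sigma_k\|^2_{L^3(B'')}+c\inf_{a\in\R}\avg_{B''}|\sigma_k-a|+o(1).
\end{equation}
If the assertion fails, then along a subsequence there are balls $B''_k$ concentric with $B'$ on which the left-hand side equals a fixed $t\in(0,1/(2c_2))$. Rescale $B_k''$ to $B$ and normalize $\tau_k$ by a similarity. A further subsequence converges near $\overline B$ to a similarity. This is clear if the radii stay away from zero. Otherwise it follows from the compactness of quasiconformal maps and Liouville's theorem.

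The dilatations tend to $1$ and the Jacobians converge as measures. Hence the local $L^3$ norms of $D\tau_k$ converge, and $D\tau_k$ converges strongly in $L^3(B)$. Now
\[
\sigma_k=\tfrac13\log\det D\tau_k+\varphi_k'\circ\tau_k-\varphi_k ,
\]
and the gradients of the last two terms tend to zero in $L^3$. Thus $\sigma_k-a_k\to0$ in measure for suitable constants $a_k$, and also in $L^1$ because $D\sigma_k$ is bounded in $L^3$. Then \eqref{riccati} gives $t\le c_2t^2$, a contradiction.

We now mollify at a variable scale. Choose smooth functions $\zeta:V\to[0,1]$ and $s:V\to[0,\infty)$ with $\zeta=1$ and $s=0$ on $Z_1$, $\zeta=0$ on $Z_2$, and $s>0$ on the support of $1-\zeta$. Multiplying $s$ by a small constant, we arrange that near $\overline O$ we have $|Ds|+s|D^2s|\le1$, and that the balls of center $x$ and radius $s(x)$ stay in a compact subset of $V$. With an even mollifier $\varrho\in C_c^\infty(B)$ set
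\[
\tilde\tau_k(x):=\int\tau_k(x+s(x)z)\varrho(z)\,dz,\qquad\hat\tau_k:=\zeta\tilde\tau_k+(1-\zeta)\,\id .
\]
Where $s=0$, the maps $\tilde\tau_k$ and $\tau_k$ agree up to second order. Where $s(x)>0$, we take averages over the ball of center $x$ and radius $s(x)$, and put $J:=\avg D\tau_k$ and $\lambda:=\exp\avg\log|D\tau_k|$. Since $|D\log|D\tau_k||\le\beta_k$, the inequalities of Jensen and Trudinger give $\lambda\le\avg|D\tau_k|$ and $\avg|D\tau_k|^2\le c\lambda^2$. Consequently
\[
s^{-1}\avg|D\tau_k-J|\le c\avg|D^2\tau_k|\le c\lambda(\avg\beta_k^2)^{1/2}=o(\lambda/s),
\]
uniformly in $x$. It follows that $|J|\ge\lambda/2$, and that $J$ is at distance $o(\lambda)$ from $\R_+\SO(3)$. Differentiating under the integral and using $\int z\varrho=0$, we find
\[
|D\tilde\tau_k-J|=o(\lambda),\qquad|D^2\tilde\tau_k|\le c\lambda(\avg\beta_k^2)^{1/2}.
\]
So $\tilde\tau_k$ has positive Jacobian and dilatation tending to $1$. By the maximal inequality in $L^{3/2}$ it also satisfies \eqref{bk}. On the support of $1-\zeta$ it converges to the identity in $C^2$. Hence $\hat\tau_k$ has the same three properties, and it is injective on $O$ by degree theory. Finally \eqref{christoffel} and the tensoriality of $P$ show that $\hat\tau_k^*g_k$ flattens.
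\end{proof}

From now on all manifolds $M$, $M_k$ satisfy (A) and one of (C), (S), with a fixed $A$ on which constants may depend. These assumptions are scale invariant. They imply that
\begin{equation}\label{llc}
\text{any two points outside $B(x,r)$ can be joined outside $B(x,r/2A)$.}
\end{equation}
This is immediate from (S). Under (C), suppose that it fails for two points. Smoothing the indicator function of a component of $M\setminus\overline B(x,r/2A)$ and taking a regular level set, we find a closed surface in $B(x,r/A)$ which meets a path between these points an odd number of times. This is impossible, since the surface bounds modulo $2$ in $B(x,r)$.

A \emph{$K$-chart} is a $K$-quasiconformal embedding $\phi:B\to M$ with $\diam\phi(B)<\frac14\diam M$. Its \emph{center} is $\phi(0)$ and its \emph{size} is $\diam\phi(B_{1/2})$. We use that, for connected doubling spaces, it suffices to check quasisymmetry for $t=1$ \cite[Theorem 10.19]{He}. The next lemma is a local form of an argument of Heinonen and Koskela \cite{HK}.

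\begin{lemma}\label{lemqs}
Every $K$-chart is $\eta$-quasisymmetric on $B_{1/2}$, with $\eta$ depending only on $K$ and $A$.
\end{lemma}

\begin{proof}
Let $x,y,z\in B_{1/2}$ with $|x-y|\le|x-z|=:t$. Put $a:=d(\phi x,\phi z)$ and $\ell:=d(\phi x,\phi y)$, and assume $\ell\ge4Aa$. Join $\phi x$ to $\phi z$ by a minimizing geodesic. By \eqref{llc}, we can join $\phi y$ to a point outside $\phi(B)$ by a path avoiding $B(\phi x,\ell/2A)$. The preimages of these two paths contain continua in $B$ of diameter at least $t/4$, at distance at most $t$ from each other. By the Loewner property of $B$, their $3$-capacity is bounded below by an absolute constant. Testing with a truncated logarithm of $d(\phi x,\phi(\cdot))$ and using (A), we bound it above by $cK\log^{-2}(\ell/2Aa)$. Hence $\ell/a$ is bounded.
\end{proof}

In particular, for a chart of size $\rho$, the image of a ball of center $z$ and radius $t$ contained in $B_{1/2}$ contains $B(\phi(z),c(t,K)\rho)$. By restriction, a chart can be given any smaller size. It can also be recentered at any point of $\phi(B_{1/2})$, losing a bounded factor in size.

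By (A), any sequence of pointed manifolds $M_k$ with $\diam M_k\ge1$ has a subsequence converging in the pointed Gromov--Hausdorff sense to a space $X$. We realize the convergence in a common metric space. A point $p\in X$ is \emph{regular} if, for some $K$ and all large $k$, there are $K$-charts in $M_k$ with centers converging to $p$ and sizes bounded below. It is \emph{flat} if these charts can be chosen smooth and such that the pulled back metrics are $o(1)$-flat on $B$.

We need the following results from quasiconformal topology. The first three are contained in \cite{Ge,Su,TV}. The fourth is the theorem of Zorich and Gromov, see \cite{HP}.
\begin{itemize}
\item[(Q1)] Let $\tau_k:V\to\R^3$ be uniformly quasiconformal embeddings converging locally uniformly to the identity, and let $Z\subset V$ be compact. For large $k$ there are uniformly quasiconformal homeomorphisms $\bar\tau_k$ of $\R^3$, converging uniformly to the identity, with $\bar\tau_k=\tau_k$ on $Z$ and $\bar\tau_k=\id$ outside $V$.
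\item[(Q2)] Let $\Sigma:=B_4\setminus\overline B_1$. Let $\chi:\Sigma\to\R^3$ be a locally quasiconformal embedding which maps $\Sigma\cap B_2$ into the bounded component of $\R^3\setminus\chi(\partial B_2)$. On any given compact set, $\chi$ agrees with a quasiconformal homeomorphism of $\R^3$ which is an orthogonal map near infinity.
\item[(Q3)] Homeomorphic quasiconformal three-manifolds are related by a locally quasiconformal homeomorphism.
\item[(Q4)] A conformal local diffeomorphism from a connected $3$-parabolic three-manifold into $\Sph^3$ is injective, and omits only a set of zero $3$-capacity.
\end{itemize}

\begin{lemma}\label{lemlimit}
Let $X'\subset X$ be an open set of regular points. Along a subsequence the following holds.
\begin{itemize}
\item[(i)] $X'$ is a quasiconformal three-manifold. For every open $U\Subset X'$ there are uniformly quasiconformal embeddings $\Phi_k:U\to M_k$ converging uniformly to the inclusion. If $q_k\to q\in U$, then $q_k\in\Phi_k(U)$ for large $k$.
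\item[(ii)] If all points of $X'$ are flat, then $X'$ is conformally flat, and the $\Phi_k$ can be chosen smooth and such that $\Phi_k^*g_k$ flattens.
\item[(iii)] If moreover $X'$ is simply connected, has $m<\infty$ ends, and $X\setminus X'$ is finite, then $X'$ is conformal to $\Sph^3$ minus $m$ points.
\end{itemize}
\end{lemma}

\begin{proof}
By Lemma \ref{lemqs}, charts $\phi_k$ of fixed size whose centers converge have a subsequence converging on $B_{1/2}$ to a quasisymmetric embedding $\phi$. By the remarks after that lemma, $\phi$ is open and the maps $\phi_k\circ\phi^{-1}$ have the properties in (i). A diagonal argument produces a countable atlas of $X'$. Its transition maps are limits of uniformly quasiconformal maps. In case (ii) they are $1$-quasiconformal, hence locally M\"obius.

We glue the local embeddings one at a time. Let $\Phi^1_k$, $\Phi^2_k$ be given on open sets $U_1$, $U_2$, the second being a coordinate domain, and let $Z_i\subset U_i$ be compact. We construct $\Phi_k$ near $Z_1\cup Z_2$. The maps $\tau_k:=(\Phi_k^2)^{-1}\circ\Phi^1_k$ converge to the identity on $U_1\cap U_2$. In case (i), we apply (Q1) to a compact neighborhood of $Z_1\cap Z_2$, and use $\Phi^1_k$ near $Z_1$ and $\Phi_k^2\circ\bar\tau_k$ near $Z_2$.

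In case (ii), choose neighborhoods $O_1\Subset U_1$ of $Z_1\setminus U_2$ and $O_2\Subset U_2$ of $Z_2\setminus U_1$ with disjoint closures. Choose also $O\Subset U_1\cap U_2$ containing the rest of $Z_1\cup Z_2$. Lemma \ref{leminterp} gives $\hat\tau_k$ on $O$, equal to $\tau_k$ in $O_1$ and to the identity in $O_2$. We use $\Phi^1_k$ on $O_1$, $\Phi^2_k\circ\hat\tau_k$ on $O$, and $\Phi_k^2$ on $O_2$.

In both cases the glued maps are injective on each member of a fixed open cover and converge to the inclusion. They are therefore injective on compact sets for large $k$. The last assertion in (i) follows from degree theory in a chart.

To prove (iii), consider on $M_k$ logarithmic cut-off functions which vanish far from the base point and near the points approximating $X\setminus X'$. By (A) their $3$-energy is arbitrarily small. Their pull-backs by $\Phi_k$ show that $X'$ is $3$-parabolic. By (Q4), the developing map identifies $X'$ with the complement in $\Sph^3$ of a compact set of zero capacity. Such a set is totally disconnected, so its points correspond to the ends of $X'$.
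\end{proof}

By (i), paths and homotopies can be transferred in both directions between compact subsets of $X'$ and $M_k$. We record what this gives for noncompact $X$.
\begin{itemize}
\item If $X'=X$ and (C) holds, then $X$ is contractible, and hence has one end.
\item If $X'=X$ and (S) holds, then $X$ is simply connected, has one end, and is simply connected at infinity.
\item If $X'=X\setminus\{q\}$ and (S) holds, then $X'$ is simply connected and has two ends, one at $q$ and one at infinity.
\end{itemize}

For $\delta>0$, let $r_\delta(x)$ be the supremum of the sizes of the smooth charts $\phi$ centered at $x$ for which $\phi^*g$ is $\delta$-flat on $B$. Normal coordinates show that $r_\delta$ is locally bounded away from zero.

\begin{lemma}\label{lemeps}
There is $\eps_1=\eps_1(A)>0$ such that, if $0<R\le\diam M$, $0<\delta\le\eps_1$ and $c_0\,\calC(B(x,R))\le\delta$, then $r_\delta(x)\ge\eps_1R$.
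\end{lemma}

\begin{proof}
Suppose that there is a counterexample $M_k$, with $\delta=\delta_k$, for each $\eps_1=k^{-2}$. Starting from $y=x$, we replace $y$ by a point of $B(y,kr_\delta(y))$ at which $r_\delta$ is less than $r_\delta(y)/2$, as long as there is one. This stops at a point $x_k$, and $B(x_k,kr_\delta(x_k))\subset B(x,3R/k)$. We rescale so that $r_\delta(x_k)=1$. Then $r_\delta\ge1/2$ on $B(x_k,k)$ and $\diam M_k\to\infty$.

Every point of a limit $X$ of $(M_k,x_k)$ is flat. By Lemma \ref{lemlimit} and the remarks after it, $X$ is conformal to $\R^3$, and we place the base point at the origin. Fix $t$ such that $B_{t/2}$ has diameter larger than $2$ in $X$. We apply Lemma \ref{lemimprove} to $\Phi_k^*g_k$ on $\overline B_{2t}$, and obtain $\psi_k\to\id$ such that $(\Phi_k\circ\psi_k)^*g_k$ is $\delta_k$-flat. The preimage of $x_k$ tends to the origin. The ball of radius $t$ around it gives a chart which shows that $r_\delta(x_k)\ge2$, a contradiction.
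\end{proof}

It remains to treat the necks around points where the Cotton curvature concentrates. Assume (S), so that $M$ is simply connected, and let $\chi:\Sigma\to M$ be a $2$-quasiconformal embedding. The sphere $\chi(\partial B_2)$ divides $M$ into two components. We call the one containing $\chi(\Sigma\cap B_2)$ the \emph{inside}. We say that $\chi$ is a \emph{collar around $q$} if $q$ lies in the inside but not in $\chi(\Sigma)$, and the union of the inside and $\chi(\Sigma)$ has diameter less than $\frac14\diam M$. Its \emph{size} is $\rho:=\diam\chi(\partial B_2)$.

By \eqref{llc}, the inside has diameter at most $c\rho$. Lemma \ref{lemqs}, applied along chains of small balls in $\Sigma$, shows that the inside contains $B(q,\rho/c)$. For the same reason, collars around $q_k\to q$ with sizes bounded above and below have a subsequence converging locally uniformly to an embedding of $\Sigma$ into $X\setminus\{q\}$.

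\begin{lemma}\label{lemneck}
There is $L=L(A)\ge2$ with the following property. Assume {\rm(S)}, $L\rho\le\diam M$ and $\calC(S(q,\rho/L,L\rho))\le1/L$. Then there is a collar $\chi'$ around $q$ with size in $[2\rho,L\rho]$.

If a collar $\chi$ around $q$ of size $\rho$ is given, then $\chi'$ can be chosen such that, for some $R\ge2$, there is an $L$-quasiconformal embedding of $B_{4R}\setminus\overline B_1$ into $M$ which equals $\chi$ for $|x|<2$ and $\chi'(\cdot/R)$ for $|x|>R$.
\end{lemma}

\begin{proof}
Consider counterexamples $(M_k,q_k)$ with $L=k$ and $\rho=1$, converging to $(X,q)$. By Lemma \ref{lemeps}, every point of $X\setminus\{q\}$ is flat. Hence $X\setminus\{q\}$ is conformal to $\R^3\setminus\{0\}$, with $q$ corresponding to the origin.

For a fixed large $R$ and all large $k$, the map $\Phi_k(R\,\cdot)$ is a collar with size in $[2,k]$. Indeed, by \eqref{llc} all points far from $\Phi_k(\partial B_{2R})$ lie on one side of this sphere, and the image of a radial path shows that this is the outer side. Moreover, $q_k$ is joined by a short geodesic to the image of a point near the origin. This proves the first assertion.

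For the second, we may assume that the given collars $\chi_k$ converge to a quasiconformal embedding $\chi:\Sigma\to\R^3\setminus\{0\}$. Both $\chi(\Sigma\cap B_2)$ and the origin lie in the bounded component of $\R^3\setminus\chi(\partial B_2)$, since otherwise the insides of $\chi_k$ would not be uniformly bounded. Let $h$ be given by (Q2), with $h=\chi$ near $\partial B_2$. The maps $\tau_k:=(\Phi_k\circ h)^{-1}\circ\chi_k$ converge to the identity near $\partial B_2$, and we apply (Q1) there. We use $\chi_k$ for $|x|\le2$ and $\Phi_k\circ h\circ\bar\tau_k$ for $2\le|x|<4R$. The two maps agree near $\partial B_2$ and take values on opposite sides of its image, so they define uniformly quasiconformal embeddings. For large $R$ these equal $\Phi_k$ composed with an orthogonal map for $|x|>R$. Thus $M_k$ is not a counterexample for large $k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thbounded}]
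We begin with the converse. Let $F$ be $\eta$-quasisymmetric. The preimage of $S(x,s,r)$ lies in a round shell centered at $F^{-1}(x)$ whose image is contained in $S(x,s/A',A'r)$, with $A'=2\eta(1)$. Round shells in $\R^3$ and $\Sph^3$ are simply connected, which gives (S).

Now consider any sequence of pointed manifolds satisfying the assumptions, with $\diam M_k\ge1$, which converges to $X$, and such that the measures $|\Cot|\,dv$ converge to a measure $\mu$. We claim that every $p\in X$ is regular. It suffices to find, in any subsequence, a further subsequence along which this holds.

Fix $\eps'>0$ with $3c_0\eps'\le\eps_1$ and $2\eps'\le1/L$. We prove the claim for all such sequences and all points with $e:=\mu(\{p\})\le m\eps'$, by induction on $m$. Since $e\le E$, this is enough. If $e\le2\eps'$, the claim follows from Lemma \ref{lemeps}.

Let $2\eps'<e\le m\eps'$ and $p_k\to p$. Choose $r\le1$ with $\mu(\overline B(p,3r))<e+\eps'$. Among the balls centered in $\overline B(p_k,r)$ with total Cotton curvature at least $e-\eps'$, let $B(q_k,s_k)$ be one of smallest radius. Then $s_k\to0$, $q_k\to p$ and, for large $k$,
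\begin{equation}\label{neckenergy}
\calC(S(q_k,s_k,r))\le2\eps' .
\end{equation}
Let $Y$ be a limit of $(M_k,s_k^{-2}g_k,q_k)$. By minimality of $s_k$, the atoms of the corresponding limit measure have mass at most $e-\eps'$. By the induction hypothesis, all points of $Y$ are regular. So $Y$ is a simply connected three-manifold with one end. By Poincar\'e duality it is contractible. It is also simply connected at infinity, and therefore homeomorphic to $\R^3$, by \cite{Ed} and the Poincar\'e conjecture \cite{MT}. By (Q3) we may identify $Y$ with $\R^3$ as a quasiconformal manifold.

Lemma \ref{lemneck}, with $\rho=Ls_k$, provides collars $\chi_k$ around $q_k$ with sizes in $[2Ls_k,L^2s_k]$. After rescaling, a subsequence converges to an embedding $\chi:\Sigma\to Y$ with bounded inside. We extend $\chi$ inward by (Q2), and glue near $\partial B_{3/2}$ by (Q1), exactly as in the proof of Lemma \ref{lemneck}. This gives $K$-quasiconformal embeddings of $B_4$ into $M_k$ which agree with $\chi_k$ for $|x|\ge3/2$, where $K$ does not depend on $k$.

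We extend these embeddings outward by the second part of Lemma \ref{lemneck}. By \eqref{neckenergy}, this is possible as long as the last collar has size at most $r/L$. Each step at least doubles the size, and adds a piece lying outside the previous sphere. The result is an embedding of a Euclidean ball with dilatation at most $\max\{K,L\}$, whatever the number of steps. After rescaling its domain to $B$, it is a chart of size at least $r/L$. The image of $B_{1/2}$ is the inside of the last collar, which contains $p_k$ for large $k$. Hence $p$ is regular, and the claim is proved.

Suppose that the theorem fails for compact manifolds. Then there is a sequence with $\diam M_k=1$, no subsequence of which is uniformly quasisymmetric to $\Sph^3$. By the claim and Lemma \ref{lemlimit}, along a subsequence there are uniformly quasiconformal homeomorphisms $\Phi_k:X\to M_k$. The manifold $X$ is closed and simply connected, so it can be identified with $\Sph^3$ by \cite{MT} and (Q3). The quasisymmetry condition with $t=1$ holds uniformly for the maps $\Phi_k$. For triples in a small ball this follows from Lemma \ref{lemqs}, and for the other triples from the uniform convergence. This is a contradiction.

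For noncompact manifolds, the claim applied at the base points gives $K$ and $\rho_0>0$, depending only on $A$ and $E$, such that every point is the center of a $K$-chart of size at least $\rho_0$. By scale invariance, a fixed point of $M$ is the center of $K$-charts of arbitrarily large size. We rescale their domains so that the image of the unit ball has diameter $1$. By Lemma \ref{lemqs} the domains exhaust $\R^3$, and a subsequence converges to an $\eta$-quasisymmetric, $K$-quasiconformal embedding of $\R^3$ into $M$. This embedding is proper and open, hence onto.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thsmall}]
Let $M$ be noncompact and $c_0\,\calC(M)<\eps_1$. By Lemma \ref{lemeps}, $r_\delta=\infty$ for all $\delta\in(c_0\,\calC(M),\eps_1]$. The corresponding charts are $(1+c\delta)$-quasiconformal, with $c$ absolute. We let their size tend to infinity and $\delta$ decrease to $c_0\,\calC(M)$. The last step of the previous proof gives the homeomorphism, and \eqref{linear} follows from the lower semicontinuity of the dilatation.

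Let $M$ be compact. If $\eps$ is small, there is a $2$-quasiconformal diffeomorphism $\Phi:\Sph^3\to M$ which is quasisymmetric with a control depending only on $A$. Otherwise we would have a sequence with $\diam M_k=1$ and $\calC(M_k)\to0$, no subsequence of which admits such maps uniformly. By Lemma \ref{lemeps}, all points of a limit $X$ are flat. By Lemma \ref{lemlimit}, $X$ is diffeomorphic to $M_k$, hence simply connected, hence conformal to $\Sph^3$. The maps $\Phi_k$ then give a contradiction as above.

We read $\Phi^*g$ in stereographic coordinates and normalize its determinant to $1$. The resulting metric $\hat g$ on $\R^3$ is bi-Lipschitz to the Euclidean one with an absolute constant, and its total Cotton curvature is $\calC(M)$. The noncompact case gives a homeomorphism $G:\R^3\to(\R^3,\hat g)$ satisfying \eqref{linear}. After precomposition with a similarity, $G$ fixes $0$ and $e_1$. It extends to a quasiconformal homeomorphism of the round sphere which has bounded dilatation and fixes $0$, $e_1$ and $\infty$, and is therefore uniformly quasisymmetric. The map $\Phi\circ G$ has the required properties.
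\end{proof}

\begin{proof}[Proof of Theorem \ref{thexample}]
Let $H$ be a handlebody of genus two. Remove an open ball from its interior, and consider two disjoint boundary-parallel arcs with endpoints on the resulting sphere. By a theorem of Myers \cite[Theorem 1.1]{My}, the arcs are homotopic, with fixed endpoints, to disjoint embedded arcs whose exterior $Q$ is irreducible, has incompressible boundary, and contains no essential annulus or torus. The ball and a regular neighborhood of the new arcs form a handlebody of genus two. We thus obtain an orientation-preserving embedding $\iota:H\to\mathrm{int}\,H$ with $Q=H\setminus\mathrm{int}\,\iota(H)$. It is trivial on fundamental groups, and hence null-homotopic because $H$ is aspherical.

Glue the two boundary components of $Q$ by $\iota$. The resulting closed manifold $\hat Q$ is Haken and atoroidal \cite[Lemma 2.1]{My}, so it is hyperbolic by Thurston's theorem \cite{Th}. Its infinite cyclic cover is a chain of copies $Q_j$, $j\in\mathbb Z$, of $Q$. Let $u$ be a smooth function on this cover which increases by $1$ under the deck transformation $Q_j\to Q_{j+1}$. We give the cover the conformally flat metric $e^{2u}g_{\rm hyp}$.

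Let $H_0\subset H_1\subset\cdots$ be copies of $H$, each included in the next by $\iota$, so that $H_j=H_0\cup Q_1\cup\dots\cup Q_j$. We extend the metric smoothly over $H_0$ and set $M_\infty:=\bigcup_jH_j$. We obtain $M_k\cong\Sph^3$ by attaching to $H_k$ the complementary handlebody of a genus two Heegaard splitting, with $e^{2k}$ times a fixed smooth extension of the metric. The Cotton tensor is supported in the two caps, so $\calC(M_k)$ does not depend on $k$.

The piece $Q_j$ has bounded geometry at scale $e^j$, and the outer cap at scale $e^k$. The set $H_j$ has diameter comparable to $e^j$ and volume comparable to $e^{3j}$. A ball centered in one of these pieces, with radius small compared to the scale of the piece, is contractible and has Euclidean volume up to a constant. Any other ball of radius $r\le\diam M_k/A$, with $A$ large, has volume comparable to $r^3$ and lies in some $H_i$ with $i<k$ and $e^i\le cr$. It is then contractible in $H_{i+1}$. Thus (A) and (C) hold uniformly for $k\le\infty$.

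On the other hand, $\partial H_j$ is incompressible in $\bigcup_{i\ge1}Q_i$. An essential loop on $\partial H_j$ therefore cannot be contracted without entering one of the caps. It follows that $M_\infty$ is not simply connected at infinity, and so is not homeomorphic to $\R^3$. Taking $j=\lfloor k/2\rfloor$, we see that the best constant in (S) for $M_k$ tends to infinity. By the converse in Theorem \ref{thbounded}, the manifolds $M_k$ are not uniformly quasisymmetric to $\Sph^3$.
\end{proof}

\end{document}
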